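\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,eucal,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eop{\hspace*{\fill}{\footnotesize$\blacksquare$}}
\newcommand{\pf}{{\em Proof.}\quad}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\title[Elation quadrangles of even order]{Kantor families in $2$-groups, and elation quadrangles of even order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite elation generalized quadrangle of even order $(s,s)$ is a translation generalized quadrangle. For skew translation quadrangles this was a conjecture of Payne, settled by Ott and Feng. More generally, we determine the groups with a Kantor family of type $(s,t)$, with $s$ even and $s\le t$, up to one hypothetical series. Such a group is elementary abelian with $t\in\{s,s^2\}$, or it is the elation group of the Hermitian quadrangle $\mH(4,q^2)$, or it is one explicit special group with $(s,t)=(q^4,q^5)$ and $q\ge4$.
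\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most known finite generalized quadrangles are obtained from groups with a Kantor family. The quadrangles which arise directly in this way are the elation generalized quadrangles (EGQs), and the basic problem about them is to decide which groups and which parameters can occur; see \cite{PT,LEGQ}. The first general answer was given in 1988.

\begin{theorem}[D. Frohardt \cite{Fro}]
\label{fro}
A finite group with a Kantor family of type $(s,t)$, $s\le t$, is a $p$-group.
\end{theorem}

The question is then which $p$-groups appear. For $p=2$, the work has concentrated on skew translation generalized quadrangles (STGQs), in which the elation group is assumed to contain $t$ symmetries about the elation point. Under a related hypothesis, Frohardt arrived at three classes of groups, and asked whether the last two are nonempty. Examples in the second class, of type $(q^2,q)$, were found by Rostermundt \cite{Roster} and K.~Thas \cite{Basic}. In \cite{KT}, Thas excluded the third class after reducing it to STGQs of even order $(s,s)$. Those quadrangles are the subject of a conjecture of Payne from 1975 \cite{Payne}. It was confirmed for $s=8$ by Bamberg, Glasby and Swartz \cite{BGS}, and for nonsquare $s$ by Ott \cite{Ott}; a shorter ending for Ott's proof is given in \cite{KT}. Feng then supplied the missing step for square $s$.

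\begin{theorem}[U. Ott \cite{Ott}, T. Feng \cite{Feng}]
\label{ottfeng}
An STGQ of even order $(s,s)$ is a translation generalized quadrangle.
\end{theorem}

These proofs all start from the given group of symmetries. The published structure results for other EGQs that we know of require a parameter to be prime \cite{BTVM,BPS}, or impose normality or commutativity conditions on the Kantor family \cite{CF,H}.

In this paper we show that no hypothesis is needed.

\begin{theorem}
\label{main1}
A group with a Kantor family of type $(s,s)$, $s$ even, is an elementary abelian $2$-group. Hence every finite EGQ of even order $(s,s)$ is a translation generalized quadrangle.
\end{theorem}

The method also handles $s<t$, where nonabelian groups do occur. The special groups $q^{1+2m}_{\pm}$ in the next statement are defined in section \ref{forms}.

\begin{theorem}
\label{main2}
Let $K$ be a group with a Kantor family $(\mF,\mF^*)$ of type $(s,t)$, where $s$ is even and $s<t$. Put $q=t/s$. Then one of the following holds.
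\begin{itemize}
\item[(1)] $(s,t)=(q,q^2)$ and $K$ is elementary abelian.
\item[(2)] $(s,t)=(q^2,q^3)$, $K\cong q^{1+6}_-$ is isomorphic to the elation group of $\mH(4,q^2)$, and $\mF$ projects onto a spread of the elliptic quadric $\mathcal{Q}^-(5,q)$.
\item[(3)] $(s,t)=(q^4,q^5)$, $q\ge4$ and $K\cong q^{1+12}_+$.
\end{itemize}
\end{theorem}

Cases (1) and (2) occur for every power $q$ of $2$. We know no example in case (3), but we have not been able to exclude it. So, apart from this one series, the parameters are those of classical quadrangles, as predicted by the Main Parameter Conjecture discussed in \cite{STGQ}.

\begin{corollary}
Let $\Gamma$ be a finite EGQ of order $(s,t)$ with $s\le t$, where $s$ is even and not a square. Then $\Gamma$ is a translation generalized quadrangle, and $t\in\{s,s^2\}$.
\end{corollary}

\begin{remark}{\rm
By Theorem \ref{main1} and \cite[chapter 8]{PT}, the EGQs of even order $(s,s)$ are precisely the quadrangles defined by generalized ovals. In particular the elation point and all lines on it are regular. Theorem \ref{ottfeng} takes the regularity of the elation point as its hypothesis; here it is part of the conclusion.}
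\end{remark}

We do not use Theorem \ref{ottfeng}, and so obtain a new proof of it. Some of our tools have earlier sources. The device of factoring out a maximal subgroup of the Frattini subgroup is Ott's. Lemma \ref{lin} appears in \cite[section 2.1]{Feng}, and the trace argument at the end of section \ref{nopolar} is a form of Feng's last step. Lemmas \ref{parity}, \ref{two} and \ref{kernel} adapt arguments for translation quadrangles from \cite[chapters 1 and 8]{PT}. The main new ingredient is Proposition \ref{dich}, which shows that the squaring map of the group is almost determined by the Kantor family.

\subsection*{Organization}

Sections \ref{defs} and \ref{nota} contain the definitions and the basic counting identities. In section \ref{frat} we show that the Frattini subgroup consists of symmetries, and in section \ref{squares} we analyze the squaring map. Theorem \ref{main1} is proved in section \ref{square}, and Theorem \ref{main2} in section \ref{nonsquare}.

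\section{Synopsis of definitions}
\label{defs}

\subsection{Kantor families}

Let $K$ be a group of order $s^2t$, with $s,t\ge2$. A {\em Kantor family} of type $(s,t)$ in $K$ consists of subgroups $\mF=\{A_0,\dots,A_t\}$ of order $s$ and $\mF^*=\{A_0^*,\dots,A_t^*\}$ of order $st$, such that $A_i\le A_i^*$ and
\[
A_iA_j\cap A_l=\{\id\},\qquad A_i\cap A_j^*=\{\id\}
\]
whenever $i,j,l$ are distinct. Such families are equivalent to EGQs of order $(s,t)$ with elation group $K$ \cite[section 8.2]{PT}. The quadrangle is a {\em translation generalized quadrangle} if $K$ is abelian. We will use the standard fact \cite[1.2.2]{PT} that
\begin{equation}
\label{div}
s+t\ \text{ divides }\ st(s+1)(t+1).
\end{equation}

The axioms give $K=A_i^*A_j$ for $i\ne j$. They also show that the sets on the right of
\begin{equation}
\label{part}
K\ =\ A_i^*\ \sqcup\ \bigsqcup_{j\ne i}\,(A_j\setminus\{\id\})A_i
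\end{equation}
are pairwise disjoint, and equality follows by counting. In particular the $A_j$ generate $K$.

\subsection{Functions on binary vector spaces}
\label{forms}

Let $V$ be a finite $\F_2$-space with dual $V^\vee$. The Fourier transform of a function $f$ on $V$ is $\widehat f(\xi)=\sum_vf(v)(-1)^{\xi(v)}$, and likewise with $V$ and $V^\vee$ interchanged. We write $\one_X$ for the indicator function of a set $X$.

Let $Q$ be a quadratic form on $V$, with polar form $\beta$ and radical $R=V^\perp$. Then $|V:R|=d^2$ for a power $d$ of $2$. We write $\beta(v)$ for the functional $\beta(v,\cdot)$, so that $\beta$ identifies $V/R$ with the annihilator $R^\circ\le V^\vee$. The following facts are standard.
\begin{itemize}
\item[(a)] The Fourier transform of $(-1)^Q$ equals $\pm|V|/d$ on one coset of $R^\circ$, and vanishes elsewhere.
\item[(b)] If $Q(R)=0$, then $\sum_v(-1)^{Q(v)}=\pm|V|/d$. The sign is $+$ precisely when the form induced on $V/R$ is hyperbolic.
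\item[(c)] In the hyperbolic case, $V/R$ has $(d-1)(d/2+1)$ nonzero singular vectors. Its maximal totally singular subspaces have order $d$, and every other totally singular subspace lies in at least two of them.
\end{itemize}
We also need the description of the minimum weight words of the Reed--Muller codes \cite[chapter 13]{MS}.
\begin{itemize}
\item[(d)] If a polynomial function $\F_2^m\to\F_2$ of degree at most $r$ is nonzero at exactly $2^{m-r}$ points, then these points form an affine subspace.
\end{itemize}

A central extension of one elementary abelian $2$-group by another is determined up to isomorphism by its squaring map. For $q$ even, $q^{1+2m}_+$ and $q^{1+2m}_-$ denote the central extensions of $\F_q^{2m}$ by $\F_q$ whose squaring map is a nondegenerate quadratic form over $\F_q$, hyperbolic and elliptic respectively.

\section{Notation and linear characters}
\label{nota}

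{\bf From now on, $K$ has a Kantor family of type $(s,t)$, with $s$ even and $s\le t$.} By Theorem \ref{fro}, $K$ is a $2$-group. Put $s=2^n$ and $h=t/s$.

Let $\Phi$ be the Frattini subgroup of $K$, and let $V=K/\Phi$, written additively. Let $B_i\le B_i^*$ be the images of $A_i\le A_i^*$ in $V$, and let $U_i\ge T_i$ be their respective annihilators in $V^\vee$. We have $T_i\ne0$ since $A_i^*$ is a proper subgroup. For $i\ne j$ we have $T_i\cap U_j=0$ since $A_i^*A_j=K$. For $\xi\in V^\vee$ put
\[
N(\xi)=|\{i\ \vert\ \xi\in U_i\}|.
\]

\begin{lemma}
\label{lin}
Let $\xi\ne0$. If $\xi$ lies in some $T_i$, then $N(\xi)=1$. Otherwise $N(\xi)\in\{0,h+1\}$.
\end{lemma}

\pf
The first claim is clear. If $\xi\in U_i\setminus T_i$, sum the character $(-1)^\xi$ over both sides of (\ref{part}). This gives $0=s\big(s(N(\xi)-1)-t\big)$. \eop\\

Two identities follow at once. For each $i$,
\begin{equation}
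\label{local}
\sum_{j\ne i}\big(|U_i\cap U_j|-1\big)=h\big(|U_i|-|T_i|\big),
\end{equation}
and for each subset $X$ of $V^\vee\setminus\{0\}$,
\begin{equation}
\label{global}
\sum_i\big(|U_i\cap X|+h|T_i\cap X|\big)=(h+1)\,\big|\{\xi\in X\ \vert\ N(\xi)\ne0\}\big|\le(h+1)|X|.
\end{equation}

Let $M$ be a subgroup of index $2$ in $\Phi$ which is normal in $K$. Then $\Phi/M\cong\F_2$ is central in $K/M$, and $g\Phi\mapsto g^2M$ is a nonzero quadratic form on $V$. Its polar form is induced by commutation. We call the quadratic forms which arise in this way the {\em forms of $K$}.

\section{The Frattini subgroup consists of symmetries}
\label{frat}

Put $\mS=\bigcap_iA_i^*$.

\begin{proposition}
\label{sym}
We have $\Phi\le\mS$.
\end{proposition}

\pf
Put $x_i=|A_i\cap\Phi|$, so that $|U_i|=|V|x_i/s$. Call $i$ {\em good} if $x_i=1$ and {\em bad} otherwise, and let $b$ be the number of bad indices. If $i$ is good then $A_i$ is elementary abelian. Put $F=\sum_i(|T_i|-1)\ge t+1$. Taking $X=V^\vee\setminus\{0\}$ in (\ref{global}) and multiplying by $s/|V|$, we get
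\begin{equation}
\label{bad}
b\ \le\ \sum_i(x_i-1)\ \le\ s-1-\frac{s}{|V|}\,(hF+h-t).
\end{equation}
So $b\le s-2$, and at least $t-s+3$ indices are good.

Suppose that the proposition is false. Since $|T_i|=|K:A_i^*\Phi|$, the minimum $\tau$ of the $|T_i|$ satisfies $2\le\tau\le s/2$. Fix $i$ with $|T_i|=\tau$, and choose it bad if possible. Put $H=A_i^*\Phi$. Then $\Phi(H)$ is normal in $K$ and contained in $\Phi$. It is not equal to $\Phi$, for otherwise $H=A_i^*\Phi(H)=A_i^*$. So there is a subgroup $M\ge\Phi(H)$ of index $2$ in $\Phi$ which is normal in $K$. The corresponding form $Q$ vanishes on $B_i^*$, and on $B_j$ for each good $j$.

For good $j\ne i$ we have $V=B_i^*+B_j$. As $Q\ne0$, there is a $y\in V$ with $\beta(y,B_i^*)\ne0$. For each good $j\ne i$ choose $u_j\in B_i^*$ with $y+u_j\in B_j$. Then $\beta(y+u_j)$ is a nonzero element of $U_j$. Moreover $\beta(u_j,y)=Q(y)$, because $Q(y+u_j)=0$. So $\beta(u_j)$ lies in a fixed affine hyperplane of the subspace $\beta(B_i^*)$ of $T_i$, and $\beta(y+u_j)$ takes at most $\tau/2$ values. By Lemma \ref{lin},
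\begin{equation}
\label{good}
\text{at most $(h+1)\tau/2$ indices $j\ne i$ are good.}
\end{equation}
Hence $t-s+2\le(s+t)/4$, which is false if $h\ge2$. So $s=t$.

Put $\epsilon=1$ if $i$ is bad and $\epsilon=0$ otherwise. By (\ref{good}),
\begin{equation}
\label{manybad}
b\ \ge\ s-\tau+\epsilon\ \ge\ s/2.
\end{equation}
Apply (\ref{local}) to a good index $j$. Since $|U_j\cap U_l|\ge|U_j||U_l|/|V|=|V|x_l/s^2$, it gives
\[
\frac{|V|}{s^2}\,(s+b)\ \le\ \sum_{l\ne j}|U_j\cap U_l|\ <\ s+\frac{|V|}{s}.
\]
Thus $|V|b<s^3$, and so $|V|\le s^2$. Now (\ref{bad}) yields $b\le s-(F+1)/s$.

If $\epsilon=0$, then $|T_l|\ge2\tau$ for every bad $l$, by the choice of $i$. So in both cases $F\ge(s+1)(\tau-1)+(1-\epsilon)b\tau$. As $b\tau\ge s$, we get $(F+1)/s>\tau-\epsilon$. Therefore $b<s-\tau+\epsilon$, contrary to (\ref{manybad}). \eop\\

As $A_i\cap\mS=\{\id\}$, all the $A_i$ are elementary abelian. They generate $K$, so $\Phi=[K,K]$. Hence every form of $K$ vanishes on all the $B_i$ and has a nonzero polar form. Put
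\[
c=|\Phi|,\qquad w=t/c,\qquad C=\mS/\Phi=\bigcap_iB_i^*,\qquad D=\bigcup_iB_i.
\]
For $i\ne j$ we now have $V=B_i\oplus B_j^*$ and $V^\vee=T_i\oplus U_j$, with
\[
|V|=s^2w,\qquad |B_i|=|T_i|=s,\qquad |B_i^*|=|U_i|=sw,\qquad |B_i^*\cap B_j^*|=w.
\]
The set $D$ has $st+s-t$ elements, it maps injectively into $V/C$, and
\begin{equation}
\label{Dhat}
\widehat{\one_D}=sN-t.
\end{equation}
Substituting these orders in (\ref{global}), we find
\begin{equation}
\label{zero}
(h+1)\,\big|\{\xi\in V^\vee\ \vert\ N(\xi)=0\}\big|=s(s-1)(w-h^2).
\end{equation}
In particular $w\ge h^2$, that is, $c\le s/h$.

\section{The squaring map}
\label{squares}

\begin{proposition}
\label{dich}
Let $Q$ be a form of $K$, with polar form $\beta$ and radical $R$. Then one of the following holds.
\begin{itemize}
\item[(P)] $B_i^\perp=B_i^*$ for all $i$, and $R=C$.
\item[(E)] $s=t\ge8$, $Q(R)=0$, and $V/R$ is hyperbolic of order $4s^2$. Moreover $R\le C$ and $|C:R|\le2$.
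\end{itemize}
\end{proposition}

We call $Q$ {\em polar} in case (P) and {\em exceptional} in case (E).\\

\pf
Since $K$ has a form, $c\ge2$, and so $s\ge2h$. Put $|V:R|=d^2$. If $B_i^\perp=B_i^*$ for all $i$, then $R=\bigcap_iB_i^\perp=C$. So we assume that this is not the case.

\subsection*{The space $B_i^\perp$}

Let $i$ be any index with $B_i^\perp\ne B_i^*$, and put $W=B_i^\perp$. As $|W|\ge|V|/s=|B_i^*|$, the subspace $W_0=W\cap B_i^*$ is proper in $W$. Note that $W^\perp=B_i+R\le W$.

By (\ref{part}), each $y\in W\setminus W_0$ can be written as $y=a+a'$ with $a\in B_i$ and $a'\in B_j$ for some $j$. Then $Q(y)=\beta(a,a')=\beta(a,y)=0$. So $Q$ vanishes on $W\setminus W_0$, and consequently
\[
Q(x)=\beta(x,y)\qquad\text{for all }x\in W_0,\ y\in W\setminus W_0.
\]
In particular $Q$ is linear on $W_0$. If it is zero there, it is zero on $W$.

Suppose it is not. For $y,y'\in W\setminus W_0$ the functional $\beta(y+y')$ vanishes on $W_0$, so $y+y'\in W_0$. Thus $|W:W_0|=2$. The kernel $W_1$ of $Q$ on $W_0$ is orthogonal to $W$, and $W/W_1$ is a hyperbolic plane. Hence $W_1=W^\perp=B_i+R$.

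In both cases $Q(R)=0$ and $V/R$ is hyperbolic. More precisely, one of the following holds:
\begin{itemize}
\item[(i)] $d=|B_i+R:R|\le s$;
\item[(ii)] $d=2|B_i+R:R|\le2s$, $R\le B_i^*$, and $|B_i^\perp:B_i^\perp\cap B_i^*|=2$.
\end{itemize}

\subsection*{We have $d=2s$}

Identify $V/R$ with $R^\circ$, and let $X\subseteq R^\circ$ be the set of nonzero singular vectors. Then $U_j\cap R^\circ$ is $B_j^\perp/R$. If the image of $B_j$ is a maximal totally singular subspace, then it equals $B_j^\perp/R$, and $|U_j\cap X|=d-1$. Otherwise $|U_j\cap X|\ge3d/2-1$. So (\ref{global}) gives $t+1\le(h+1)(d/2+1)$, that is,
\begin{equation}
\label{dbound}
2h(s-1)\le(h+1)d.
\end{equation}
Suppose that $d\le s$.

If $h\ge2$, then (\ref{dbound}) and $s\ge2h$ force $h=2$ and $s=d=4$, with equality in (\ref{dbound}). Then every $U_j\cap R^\circ$ is totally singular, so $N(\xi)=0$ for each nonsingular $\xi\in R^\circ$. But $c=2$ and $w=h^2$, so this contradicts (\ref{zero}).

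If $h=1$, then $d=s$ by (\ref{dbound}), and $|R|=w\le s/2$. Hence $T_j\cap R^\circ\ne0$ for all $j$. In each of the two cases above we get $|U_j\cap X|+|T_j\cap X|\ge s$. Now (\ref{global}) gives $s(s+1)\le(s-1)(s+2)$, which is false.

So $d=2s$, and (i) never occurs. For every $j$, either $B_j^\perp=B_j^*$ or (ii) holds. In both cases
\begin{equation}
\label{allj}
B_j\cap R=0,\qquad R\le B_j^*,\qquad |B_j^\perp:B_j^\perp\cap B_j^*|\le2,
\end{equation}
and $B_j^\perp/(B_j+R)$ is a hyperbolic plane. In particular $R\le C$.

\subsection*{We have $h=1$}

By what we just saw, $|U_j\cap X|=3s-1$. The annihilator of $B_j^*+B_j^\perp$ is $T_j\cap\beta(B_j)$, and it has order at least $s/2$ by (\ref{allj}). So $|T_j\cap X|\ge s/2-1$. If $h\ge2$, then (\ref{global}) gives
\[
(hs+1)(4s-3)\le(h+1)(2s^2+s-1).
\]
The left side exceeds the right side by $(2h-2)s^2-(4h-3)s+h-2$, which is positive as $s\ge4$. So $h=1$. Since $4s^2\le|V|=s^3/c$, we have $s\ge8$.

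\subsection*{We have $|C:R|\le2$}

The subspace $B_j+R$ has index $4$ in $B_j^*$, and $B_j\cap C=0$. So if $|C:R|>2$, then $|C:R|=4$ and $B_j^*=B_j\oplus C$. By (\ref{allj}), $B_j^\perp\cap B_j^*$ properly contains $B_j+R$, and therefore contains an element of $C\setminus R$. Thus every $U_j$ contains one of the three nonzero elements of $\beta(C)$. By Lemma \ref{lin} we get $s+1\le6$, a contradiction. \eop\\

Note that $|V:R|\ge s^2$ in both cases, since $C\le B_0^*\cap B_1^*$.

\begin{lemma}
\label{class}
The group $\Phi$ is central and elementary abelian.
\end{lemma}

\pf
As $K/[K,K]$ is elementary abelian, so is $\Phi/[\Phi,K]$. Suppose that $[\Phi,K]\ne\{\id\}$. Let $\widetilde K$ be a quotient of $K$, by a normal subgroup contained in $[\Phi,K]$, in which $[\widetilde\Phi,\widetilde K]$ has order $2$. Commutation is a bimultiplicative pairing $\widetilde K\times\widetilde\Phi\to[\widetilde\Phi,\widetilde K]$. Its kernels are the centralizer $L\ge\widetilde\Phi$ of $\widetilde\Phi$, and $Y=\widetilde\Phi\cap Z(\widetilde K)$. So
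\[
1<|\widetilde K:L|=|\widetilde\Phi:Y|\le c/2\le s/2.
\]
By the three subgroups lemma, $[L,L]\le Y$. A subgroup of index $2$ in $\widetilde\Phi$ which contains $Y$ is normal in $\widetilde K$. It defines a form of $K$ for which $L/\widetilde\Phi$ is totally isotropic. This form has $|V:R|\le s^2/4$, a contradiction. \eop\\

{\bf From here on, $Q:V\to\Phi$ denotes the squaring map.} The forms of $K$ are the maps $Q_\omega=\omega\circ Q$ with $0\ne\omega\in\Phi^\vee$. Their polar forms and radicals are denoted by $\beta_\omega$ and $R_\omega$. For $v\in V$ put
\[
k(v)=|\{i\ \vert\ v\in B_i^*\}|.
\]
So $k(0)=t+1$, and $k(v)=1$ for $v\in D\setminus\{0\}$.

\begin{lemma}
\label{parity}
If $Q(v)=0$, then $k(v)$ is odd.
\end{lemma}

\pf
We may assume that $v\notin D$. Let $g\in K$ be a preimage of $v$; it is an involution. If $g\notin A_i^*$, then by (\ref{part}) there is a unique $j\ne i$ such that $g=a'a$ with $a'\in A_j$ and $a\in A_i$. Both factors are nontrivial. Inverting gives $g=aa'$, so $g\notin A_j^*$, and $i$ is the index associated with $j$. The $t+1-k(v)$ indices $i$ with $g\notin A_i^*$ thus fall into pairs. \eop

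\section{Elation quadrangles of even order $(s,s)$}
\label{square}

In this section we prove Theorem \ref{main1}. {\bf We suppose that $s=t$ and $c>1$}, and derive a contradiction. Note that $|D|=s^2$.

\subsection{No form is polar}
\label{nopolar}

Suppose that $Q_{\omega_0}$ is polar, and write $\beta_0$ for its polar form. Then $|V:C|$ is a square, so $R_\omega=C$ for all $\omega\ne0$ by Proposition \ref{dich}. Hence $Q(v+u)=Q(v)+Q(u)$ for $v\in V$ and $u\in C$. So $Q(C)$ is a subgroup of $\Phi$, and $Q$ induces a quadratic map
\[
\overline Q:\ V/C\to\Phi/Q(C).
\]

We have $k(v)=N(\beta_0(v))$ and $T_i=\beta_0(B_i)$. By Lemma \ref{lin}, $k(v)\in\{0,2\}$ for $v\notin D+C$. By Lemma \ref{parity}, the zeros of $\overline Q$ are therefore exactly the $s^2$ elements of the image of $D$. Put $c_0=|\Phi:Q(C)|$, and count these zeros with the characters of $\Phi/Q(C)$. By fact (b) of section \ref{forms},
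\[
c_0s^2=|V:C|+\sum\pm|V:C|^{1/2},
\]
where the sum has $c_0-1$ terms. Now $|V:C|$ is divisible by $s^2$ and smaller than $s^4$. So $c_0s^2-|V:C|$ is not an odd multiple of $|V:C|^{1/2}$. It follows that $c_0=1$ and $|V:C|=s^2$.

Let $\rho$ be an irreducible complex representation of $K$ in which $\Phi$ acts through the character $(-1)^{\omega_0}$. As $R_{\omega_0}=C$, the group $\mS$ acts by scalars, and the character of $\rho$ vanishes outside $\mS$. So $\rho$ has degree $|K:\mS|^{1/2}=s$, and each projection $e_i=s^{-1}\sum_{a\in A_i}\rho(a)$ has trace $1$. The sums of $\rho$ over $K$ and over $A_i^*$ vanish, because both groups contain $\Phi$. Hence (\ref{part}) gives $\sum_{j\ne i}e_je_i=e_i$ for each $i$. The operator $e=\sum_ie_i$ therefore satisfies $e^2=2e$, and so it has even trace. But its trace is $s+1$, a contradiction.

{\bf So all forms of $K$ are exceptional}, and $s\ge8$.

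\subsection{We have $c=2$}

Suppose that $c\ge4$, and take three forms $Q_1$, $Q_2$ and $Q_3=Q_1+Q_2$ of $K$. Their radicals $R_1,R_2,R_3$ have the same order.

First let $R_1=R_2$. Then also $R_3=R_1$, and we work in the space $V/R_1$ of order $4s^2$. The indicator function of the set $J$ of common zeros of the three forms is $\frac14\big(1+\sum_r(-1)^{Q_r}\big)$. So $|J|=s^2+3s/2$, and all Fourier coefficients of $\one_J$ are odd multiples of $s/2$. The set $J$ contains the image of $D$, whose Fourier coefficients are multiples of $s$ by (\ref{Dhat}). The complement of this image in $J$ thus has $3s/2$ elements, and all its Fourier coefficients have absolute value at least $s/2$. Parseval's identity gives $3s/2\ge s^2/4$, contrary to $s\ge8$.

Now let $R_1\ne R_2$. Then each $R_r$ is the kernel of a nonzero functional $\ell_r$ on $C$, and $\beta_r(u)=\ell_r(u)\xi_r$ for $u\in C$, with $0\ne\xi_r\in V^\vee$. The group $\beta_3(C)$ has order $2$ and contains $\xi_1$ and $\xi_2$. So all $\xi_r$ are equal, say to $\xi$, and $\ell_3=\ell_1+\ell_2$. As the $\beta_r$ are alternating, $\xi$ vanishes on $C\setminus(R_1\cap R_2)$, and hence on $C$. So $Q_r$ is linear on $C$, and it restricts to $\epsilon_r\ell_r$ for some $\epsilon_r\in\F_2$. Since $Q_3=Q_1+Q_2$, the $\epsilon_r$ have a common value $\epsilon$. Thus
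\[
Q_r(v+u)=Q_r(v)+\ell_r(u)\big(\epsilon+\xi(v)\big)\qquad(v\in V,\ u\in C).
\]
Let $H$ be the affine hyperplane $\xi=\epsilon$. Then $Q_r$ is constant on the cosets of $C$ inside $H$, and $(-1)^{Q_r}$ sums to zero over every other coset. As $|V:C|=2s^2$, the set $H/C$ has $s^2$ elements, and the sum of $(-1)^{Q_r}$ over it is $|V|/(2s|C|)=s$. So the three forms have $(s^2+3s)/4$ common zeros in $H/C$. On the other hand, $|D\cap H|\ge(s^2-s)/2$ by (\ref{Dhat}) and Lemma \ref{lin}. Hence $s\le5$, again a contradiction.

\subsection{The case $c=2$}

Now $\dim V=3n-1$ and $\dim U_i=2n-1$. Let $f:V^\vee\to\F_2$ be the indicator function of $\bigcup_jT_j$. By Lemma \ref{lin}, $f\equiv N=\sum_j\one_{U_j}\pmod 2$. Each $U_j$ has codimension $n$, so $f$ has degree at most $n$.

Fix an index $i$. The restriction of $f$ to $U_i$ is $\one_{T_i}$, which has degree $n-1$. Since $f(\xi+\eta)-f(\eta)$ has degree at most $n-1$ in $\eta$, it follows that $f$ has degree at most $n-1$ on every coset of $U_i$. A coset $\lambda\ne U_i$ meets each $T_j$, $j\ne i$, in one point $\xi_j$, and these $2^n$ points form the support of $f$ on $\lambda$. By fact (d) of section \ref{forms}, they form an affine subspace.

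Let $v\in V\setminus B_i^*$. For $j\ne i$ let $a_j$ be the unique element of $B_i$ with $v+a_j\in B_j^*$. Then $k(v+a)$ is the multiplicity of $a\in B_i$ in the list of the $a_j$. Every nonzero functional on $B_i$ is given by a coset $\lambda$ as above, and $\lambda(a_j)=\xi_j(a_j)=\xi_j(v)$. As the $\xi_j$ form an affine subspace, $\lambda$ is either constant on the list, or takes both values equally often. By Fourier inversion, the list is uniformly distributed over an affine subspace of $B_i$. So $k$ takes only one nonzero value on $v+B_i$. By (\ref{part}), this coset contains a nonzero element of $D$, and so that value is $1$.

We have shown that $k(v)\le1$ as soon as $v$ lies outside some $B_i^*$. Therefore $B_0^*\cap B_1^*=C$, and $|V:C|=s^2$. But an exceptional form requires $|V:C|\ge2s^2$.

This contradiction shows that $c=1$, and Theorem \ref{main1} is proved. \eop

\section{Elation quadrangles of order $(s,t)$ with $s<t$}
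\label{nonsquare}

{\bf In this section $h\ge2$.} By Proposition \ref{dich}, all forms of $K$ are polar.

\begin{lemma}
\label{two}
If $v\notin D$, then $k(v)\in\{0,h+1\}$. Moreover $C=0$, and $c$ is a power of $h$.
\end{lemma}

\pf
By Lemma \ref{lin}, the function $\sum_i\one_{U_i}-\sum_i\one_{T_i}$ is divisible by the odd number $h+1$. Its Fourier transform at $v\ne0$ is $sw\one_D(v)-sk(v)$. So $w\equiv1\pmod{h+1}$, and $h+1$ divides $k(v)$ for $v\notin D$. Double counting gives
\begin{equation}
\label{count}
\sum_{v\notin D}k(v)=(t+1)s(w-1),\qquad\sum_{v\notin D}k(v)\big(k(v)-1\big)=(t+1)t(w-1).
\end{equation}
Hence $\sum_{v\notin D}k(v)(k(v)-h-1)=0$. No term is negative, so the first claim follows. As $k=t+1>h+1$ on $C$, we get $C=0$.

Since $t\equiv-s\pmod{h+1}$, condition (\ref{div}) gives $s^2\equiv1\pmod{h+1}$. The order of $2$ modulo $h+1$ is $2\log_2h$. So $s$ and $w$ are powers of $h$, and hence so is $c=hs/w$. \eop\\

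Put $Z=\{v\in V\ \vert\ k(v)=0\}$. By Lemma \ref{two},
\begin{equation}
\label{Z}
(h+1)\one_Z=h+1-k-h\one_D+t\one_{\{0\}}.
\end{equation}
Summing over $V$, we obtain
\begin{equation}
\label{sizeZ}
(h+1)|Z|=s(s-1)(w-h^2).
\end{equation}
By Lemma \ref{parity}, $Z$ contains no zero of $Q$. If $c=1$, this means that $Z$ is empty. Then $t=w=h^2$, and we are in case (1) of Theorem \ref{main2}. {\bf So from now on $c>1$.}

\subsection{The field}

\begin{lemma}
\label{kernel}
The endomorphisms of $V$ which map each $B_i$ and each $B_i^*$ into itself form a field.
\end{lemma}

\pf
By Wedderburn's theorem, it suffices to show that the kernel $L$ of such an endomorphism is $0$ or $V$. We have $L=(L\cap B_i)\oplus(L\cap B_j^*)$ for all $i\ne j$. So $s'=|L\cap B_i|$ does not depend on $i$. Writing $|L|=s'^2w'$, we have $|L\cap B_i^*|=s'w'$ and $|L\cap B_i^*\cap B_j^*|=w'$. Hence (\ref{count}) holds for the sums over $L\setminus D$, with $s'$ and $w'$ in place of $s$ and $w$. By Lemma \ref{two} we get $(w'-1)(t-hs')=0$.

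If $s'=s$, then $L=V$. If $w'=1$, then $L$ has order $s'^2$ and contains $t+1>s'+1$ subspaces of order $s'$ which meet pairwise trivially. This forces $s'=1$ and $L=0$. \eop\\

Fix a form $Q_0$ of $K$, with polar form $\beta_0$. For $\omega\ne0$, the map $\beta_\omega:V\to V^\vee$ is bijective, and sends $B_i$ to $T_i$ and $B_i^*$ to $U_i$. So $\theta_\omega=\beta_0^{-1}\beta_\omega$ lies in the field of Lemma \ref{kernel}, and $\omega\mapsto\theta_\omega$ is additive and injective. Let $\E$ be the subfield generated by the $\theta_\omega$, and put $r=|\E|\ge c$.

Both $B_i$ and $B_i^*/B_i$ are $\E$-spaces, so $c/h=s/w$ is an integral power of $r$. By Lemma \ref{two} we have $1\le c/h<r$. {\bf Therefore $c=h=q$ and $w=s$.}

The $\theta_\omega$ commute and are self-adjoint for $\beta_0$. So $\beta_0=\Tr\circ\gamma$ for a nondegenerate symmetric $\E$-bilinear form $\gamma$, where $\Tr:\E\to\F_2$ is the trace. The form $\gamma$ is alternating, because $\Tr(\lambda^2\gamma(v,v))=\beta_0(\lambda v,\lambda v)=0$ for all $\lambda\in\E$. As $|V|=s^3$, it follows that $s$ is an even power of $r$.

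For each $v$ the map $\lambda\mapsto Q_0(\lambda v)$ is additive. So there is a unique $P(v)\in\E$ with $Q_0(\lambda v)=\Tr(\lambda^2P(v))$ for all $\lambda\in\E$. The map $P$ is a quadratic form over $\E$ with polar form $\gamma$, and it vanishes on all the $B_i$. We have
\begin{equation}
\label{trace}
Q_\omega=\Tr(\theta_\omega P),
\end{equation}
since the difference of the two sides is linear and vanishes on all the $B_i$.

\subsection{The parameters}

Write $\sum_v(-1)^{Q_0(v)}=\varepsilon s^{3/2}$, with $\varepsilon=\pm1$. The cosets of $B_i$ outside $B_i^\perp=B_i^*$ contribute nothing to this sum, so the sum over $B_i^*$ has the same value. Put $\sigma=\sum_{v\in Z}(-1)^{Q_0(v)}$. By (\ref{Z}),
\begin{equation}
\label{sigma}
(q+1)\sigma=(q-t)\varepsilon s^{3/2}-q|D|+t=-qs(s-1)\big(q+\varepsilon\sqrt s\,\big).
\end{equation}

The set $Z$ is invariant under $\E^\times$, and every element of $\E$ is a square. So $\sum_{v\in Z}(-1)^{\Tr(\theta P(v))}=\sigma$ for all $\theta\in\E^\times$. Now $Z$ contains no zero of $Q$, and by (\ref{trace}) it contains no zero of $P$ either. Hence
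\begin{equation}
\label{both}
|Z|+(q-1)\sigma=0\qquad\text{and}\qquad|Z|+(r-1)\sigma=0.
\end{equation}
With (\ref{sizeZ}) and (\ref{sigma}), the first equation becomes
\[
\big(\sqrt s-q\big)\big(\sqrt s+q\big)=q(q-1)\big(q+\varepsilon\sqrt s\,\big).
\]
So either $\varepsilon=-1$ and $s=q^2$, or $\varepsilon=1$ and $s=q^4$.

In the first case $r=q$, because $r\ge q$ and $s$ is an even power of $r$. In the second case $Z\ne\emptyset$, and $r=q$ by (\ref{both}). So $\omega\mapsto\theta_\omega$ maps $\Phi^\vee$ onto $\E=\F_q$. By (\ref{trace}), the dual map identifies $\Phi$ with $\F_q$ and $Q$ with $P$. Thus $K\cong q^{1+6}_-$ if $s=q^2$, and $K\cong q^{1+12}_+$ if $s=q^4$.

If $s=q^2$, then $|D|=q^5-q^3+q^2$ is the number of zeros of $P$, so the $B_i$ form a spread of $\mathcal{Q}^-(5,q)$. All of this applies to the elation group of $\mH(4,q^2)$, which is therefore isomorphic to $K$. This is case (2) of Theorem \ref{main2}.

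\subsection{The order $(16,32)$ does not occur}

It remains to show that $q\ne2$ when $s=q^4$. Suppose that $q=2$, so that $Q=x_1x_2+\dots+x_{11}x_{12}$ on $V=\F_2^{12}$. We have $\one_Z\equiv1+k\pmod 2$, so $\one_Z$ is a polynomial function of degree at most $4$. It vanishes at all zeros of $Q$.

We claim that any such function $f$ equals $QG$ for some $G$ of degree at most $2$. Consider the graded ring $\F_2[x_1,\dots,x_{12}]/(x_1^2,\dots,x_{12}^2)$ of leading forms, with multiplication by $Q$ as a differential. This complex is a tensor product of six complexes, each with homology in degree $1$ only. So it is exact in degrees below $6$. Since $Qf=f$, the leading form of $f$ is annihilated by $Q$, and is therefore a multiple of $Q$. The claim follows by induction on the degree.

So $4\cdot\one_Z=1-(-1)^Q-(-1)^G+(-1)^{G+Q}$. Let $a\in D\setminus\{0\}$, and take Fourier transforms at $\xi=\beta_0(a)$. We have $\widehat k(\xi)=256$ and $\widehat{\one_D}(\xi)=-16$, so $\widehat{\one_Z}(\xi)=-64$ by (\ref{Z}). The transform of $(-1)^Q$ at $\xi$ is $64$. Hence the transforms of $(-1)^G$ and $(-1)^{G+Q}$ differ by $192$ at $\xi$.

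By fact (a) of section \ref{forms}, exactly one of $G$ and $G+Q$ has a nondegenerate polar form, and the transform belonging to the other one is nonzero at $\xi$. This holds for every $a$, so $D\setminus\{0\}$ lies in a proper affine subspace of $V$. That subspace contains $0$, because it contains three elements of $B_0$ with sum zero. This is impossible, since $D$ spans $V$.

Theorem \ref{main2} is proved. \eop

\begin{remark}{\rm
To remove case (3), it would suffice to show that for even $q\ge4$ a hyperbolic $12$-space over $\F_q$ has no $q^5+1$ totally singular $4$-spaces $B_i$, with $B_i\cap B_j^\perp=0$ for $i\ne j$, such that every hyperplane contains $0$, $1$ or $q+1$ of them. In case (2) we have determined the group, but we do not claim that the quadrangle is $\mH(4,q^2)$.}
\end{remark}

\end{document}
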